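\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\B{{\mathbb B}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\E{\operatorname{\mathbf E}}
\def\Av{{\mathcal A}}
\def\cI{{\mathcal I}}
\def\cL{{\mathcal L}}
\def\PU{\operatorname{PU}}
\def\tr{\operatorname{tr}}
\def\ve{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}
\title{Superrigidity and Complex Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Superrigidity fails for some complex hyperbolic lattices of small dimension.
We prove a form of it in high dimension. Let $M$ be a compact congruence
complex hyperbolic $n$-manifold of the simplest type, with $n$ large. Then
every non-constant holomorphic map from $M$ to a compact complex hyperbolic
manifold of dimension at most $n^2/5$ is totally geodesic, and $\pi_1(M)$ has
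no non-abelian free quotient. This follows from a gap theorem valid for all
cocompact lattices: in the same range, the normalized Toledo invariant of an
equivariant holomorphic map between balls is either $1$ or exponentially
small in $n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\B^n$ be the unit ball in $\C^n$ with the K\"ahler form
$\omega=-i\partial\bar\partial\log(1-|z|^2)$, and let $H=\PU(n,1)$ be its group
of automorphisms. A compact complex hyperbolic $n$-manifold is a quotient
$M=\Gamma\backslash\B^n$ by a torsion-free cocompact lattice $\Gamma$ of $H$.
An arithmetic lattice in $H$ is a {\it congruence lattice} if it contains the
image of a congruence subgroup of the corresponding simply connected group. It
is of the {\it simplest type} if this group is the special unitary group of a
Hermitian form over a CM field.

Belolipetsky and Lubotzky~\cite{BL} realized every finite group as the isometry
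group of a compact real hyperbolic manifold of any given dimension $n\ge2$.
Their starting point is a lattice with a non-abelian free quotient, which is
cut out by a congruence condition as in~\cite{Lu}. They asked what happens in
the complex hyperbolic space, and observed that for $n=2$ a free quotient is
provided by a lattice of Livn\'e~\cite{Li}. Lubotzky and Stover~\cite{LS} have
since used such a lattice to settle the case $n=2$.

Livn\'e's free quotients come from holomorphic maps onto hyperbolic curves. So
the search for them is part of an older problem, posed by Siu~\cite{Si} in 1984
for embeddings and for surjections: which holomorphic maps exist between
compact complex hyperbolic manifolds, of dimensions $n\ge2$ and $m$, apart from
the totally geodesic ones? Further examples with $n\le3$ were found by
Mostow~\cite{Mo}, Toledo~\cite{To} and Deraux~\cite{Dr}. The known rigidity
theorems impose a condition on the map. Corlette~\cite{Co} assumes that a
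characteristic number is maximal. Cao and Mok~\cite{CM} treat immersions with
$m<2n$, Du~\cite{Du} immersions with split normal bundle, and Koziarz and
Mok~\cite{KM} submersions. The superrigidity theorem of~\cite{BFMS} has a
hypothesis which comes from totally geodesic submanifolds. In a different
direction, Klingler~\cite{Kl} proved rigidity of low dimensional
representations for certain lattices defined by division algebras.
\vskip 1ex

We show that in high dimension no condition on the map is needed.

\begin{theorem}\label{main}
There are absolute constants $n_0$ and $c_0>0$ with the following property. Let
$n\ge n_0$, let $\Gamma_0$ be a cocompact congruence lattice of the simplest
type in $\PU(n,1)$, and let $\Gamma$ be a torsion-free subgroup of index at
most $e^{c_0n}$ in $\Gamma_0$. Put $M=\Gamma\backslash\B^n$, and let $N$ be any
compact complex hyperbolic manifold of dimension $m\le n^2/5$.

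\noindent
(a) Every non-constant holomorphic map $M\to N$ is a totally geodesic isometric
immersion.

\noindent
(b) Every homomorphism $\Gamma\to\pi_1(N)$ with non-cyclic image is induced by
a holomorphic or antiholomorphic totally geodesic isometric immersion.

\noindent
(c) $\Gamma$ has no non-abelian free quotient.
\end{theorem}

Thus a holomorphic map $M\to N$ is constant if $m<n$, and is constant or a
covering if $m=n$. For these $M$, Siu's embedding problem has a positive answer
in a range which is quadratic in $n$. Part~(c) says that the starting point
of~\cite{BL} is not available at any congruence level, nor within exponential
index of one.

Arithmetic enters only through a lower bound for the first eigenvalue of
$\Gamma_0$. By~\cite{BC2}, the words ``of the simplest type'' can therefore be
dropped when $n+1$ is not a power of $2$. The main part of the proof applies to
all cocompact lattices. Call a holomorphic map $f:\B^n\to\B^m$
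{\it equivariant} if $f\circ\gamma=\rho(\gamma)\circ f$ for some homomorphism
$\rho:\Gamma\to\PU(m,1)$, whose image need not be discrete. Its normalized
{\it Toledo invariant} is
$$\tau=\int_{\Gamma\backslash\B^n}f^*\omega\wedge\omega^{n-1}\Big/
\int_{\Gamma\backslash\B^n}\omega^n .$$
The Schwarz lemma gives $0\le\tau\le1$. It turns out that almost all of this
interval is forbidden.

\begin{theorem}\label{gap}
Let $n\ge n_0$ and $m\le n^2/5$, let $\Gamma$ be any cocompact lattice in
$\PU(n,1)$, and let $f:\B^n\to\B^m$ be an equivariant holomorphic map. Then
either $f$ is a totally geodesic isometric embedding, or $\tau\le e^{-2c_0n}$.
\end{theorem}

Here is an outline of the argument. Let $\ell$ be $\log\cosh^2$ of the distance,
and let $\Psi(y)$ be the mean of $\ell(f(z),f(w))^2$ over the pairs with
$\ell(z,w)=y$. This function has two unrelated properties. Applying the
Laplacian to it twice gives a positive definite function; and, because $f$ is
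holomorphic, its analytic continuation is even in $y$. We show that these
properties make $\Psi$ behave like a multiple of $y^2$, with exponential
accuracy. It follows that $f$ nearly multiplies $\ell$ by the constant $\tau$.
If $m$ is not too large, this forces $\tau$ to be exponentially close to $0$ or
to $1$. A separate argument, based on two integral formulas of degree four in
the Hessian of $f$, excludes the values close to $1$. This gives
Theorem~\ref{gap}. Finally, a non-constant map $M\to N$ with very small $\tau$
produces a very small eigenvalue, which a congruence lattice does not have.

Several of these ideas are borrowed. Playing positivity against the symmetry of
a four-point function is the conformal bootstrap, which was applied to
hyperbolic surfaces by Kravchuk, Maz\'a\v c and Pal~\cite{KMP} and by
Bonifacio~\cite{Bo}. The factor $\sin^2\pi s$ in \S3 is modelled on the double
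discontinuity of Caron-Huot~\cite{CH}. The exclusion of intermediate values of
$\tau$ ends with a quantitative form of an argument of Calabi~\cite{Ca}. One of
the two integral formulas is an approximate version of a Chern class identity
of the kind used in~\cite{CM}. The last step follows Abramovich's bound for the
gonality of modular curves~\cite{Ab}.

In \S2 we fix the notation and gather the facts we need. The statement about
even functions is proved in \S3, where no lattice appears. Both theorems are
deduced in \S4, and \S5 contains complements and the questions left open.

\section{Analytic and geometric preliminaries}

The letters $C$ and $c$ denote absolute positive constants which may change from
line to line, and $n$ is taken larger than an absolute constant whenever this is
needed. We write $a\approx b$ if $|a-b|\le Ce^{-cn}$. This relation is preserved
under multiplication by a fixed power of $n$. The symbol $O(x)$ stands for a
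quantity of norm at most $n^Cx$.

Tensors are written in unitary frames for the metric $g_{i\bar j}$ of $\omega$,
and $\Delta=\sum g^{i\bar j}\partial_i\partial_{\bar j}$. So $4\Delta$ is the
Laplace--Beltrami operator of the metric with curvatures in $[-4,-1]$. For a
cocompact lattice $\Gamma$, we denote by $\lambda_1(\Gamma)$ the least positive
eigenvalue of $-\Delta$ on $\Gamma\backslash\B^n$, and by $\E$ the mean value over
this quotient.

\subsection{}
We start with {\it radial functions}. The function
$$\ell(z,w)=\log\frac{|1-\la z,w\ra|^2}{(1-|z|^2)(1-|w|^2)}$$
separates the orbits of $H$ on pairs of points. In either variable,
$i\partial\bar\partial\ell=\omega$ and $|\partial\ell|^2=1-e^{-\ell}$. Hence $\Delta$
acts on functions of $y=\ell(z,w)\ge0$ as
$$D=(1-e^{-y})\partial_y^2+n\partial_y .$$
A smooth function $h$ on $[0,\infty)$ satisfies $h=h(0)+JDh$, where
$$Jh(y)=\int_0^y(e^x-1)^{-n}\int_0^xe^{x'}(e^{x'}-1)^{n-1}h(x')\,dx'\,dx .$$
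The operator $J$ preserves positivity. From $Dy=n$ and $2ny\le D(y^2)\le2ny+2$ we
get
\begin{equation}\label{J}
J1=\frac yn,\qquad \frac{y^2}{2n}-\frac y{n^2}\le Jy\le\frac{y^2}{2n}.
\end{equation}

For $\lambda\ge0$ let $\varphi_\lambda$ be the spherical function, defined by
$D\varphi_\lambda=-\lambda\varphi_\lambda$ and $\varphi_\lambda(0)=1$. It is bounded by
$1$ on $[0,\infty)$, and $\varphi_\lambda=1-\lambda J\varphi_\lambda\ge1-\lambda y/n$. Put
$$\psi_\lambda=J^2\varphi_\lambda=\lambda^{-2}(\varphi_\lambda-1+\lambda y/n).$$
Here and below such expressions are extended to $\lambda=0$ by continuity. As
$J\varphi_\lambda\ge0$, it follows from \eqref{J} that for $y>0$
\begin{equation}\label{psi}
0\le\psi_\lambda(y)\le\frac{y^2}{2n^2},\qquad
\psi_\lambda(y)\ge\frac{y^2}{2n^2}\Big(1-\frac{\lambda y}n-\frac2{ny}\Big).
\end{equation}

In the variable $\zeta=1-e^y$ the equation of $\varphi_\lambda$ is hypergeometric:
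$\varphi_\lambda={}_2F_1(s,n-s;n;\zeta)$, where $\lambda=s(n-s)$. Since
$y=-\sum_{k\ge1}\zeta^k/k$, we have near $\zeta=0$
\begin{equation}\label{zeta}
\psi_\lambda=\sum_{k\ge2}\frac{P_k(\lambda)-1}{nk\lambda}\,\zeta^k,\qquad
P_k(\lambda)=\prod_{j=1}^{k-1}\Big(1+\frac\lambda{j(n+j)}\Big).
\end{equation}
In particular $\psi_\lambda''(0)=1/(n(n+1))$. Pfaff's transformation gives, for
$y\ge0$,
\begin{equation}\label{pfaff}
\varphi_\lambda(y)=e^{-sy}\sum_{k\ge0}\frac{(s)_k^2}{(n)_k\,k!}(1-e^{-y})^k,
\end{equation}
where $(s)_k=s(s+1)\cdots(s+k-1)$.

\begin{theorem}\label{bochner} {\rm (Bochner--Godement, cf. \cite[Chapter~9]{Wo})}
A smooth $H$-invariant positive definite kernel on $\B^n$ has the form
$\int\varphi_\lambda(\ell(z,w))\,d\nu(\lambda)$, where $\nu$ is a positive measure on
$[0,\infty)$ all of whose moments are finite.
\end{theorem}

\subsection{}
Next, let $f:\B^n\to\B^m$ be a {\it holomorphic map}. Denote by $f_i$, $f_{ij}$,
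$f_{ijk}$ its covariant derivatives in holomorphic directions. They take values
in $f^*T\B^m$. Put
$$\alpha_{i\bar j}=\la f_i,f_j\ra,\qquad \beta_{i\bar j}=\delta_{ij}-\alpha_{i\bar j},
\qquad u=\tr\alpha,\qquad t=\tr\beta=n-u,$$
$$\theta_{ik\bar j}=\la f_{ik},f_j\ra=-\nabla_k\beta_{i\bar j},\qquad
\theta'_k=\sum_i\theta_{ik\bar i}=-\nabla_kt .$$
Thus $\alpha$ and $\beta$ are the matrices of the closed forms $f^*\omega$ and
$\omega-f^*\omega$. Both are semipositive, the second by the Schwarz lemma. We write
$\beta(v)=|v|^2-|df(v)|^2$, and regard $\theta$ as a function of three vectors,
antilinear in the last one.

\begin{prop}\label{point}
(a) $|f_{ij}|,\,|f_{ijk}|\le Ct^{1/2}$.

\noindent
(b) $|\theta(v_1,v_2,v_3)|\le6(\beta(v_1)+\beta(v_2)+\beta(v_3))$ for vectors of length
at most $1$. In particular $\theta=O(t)$.

\noindent
(c) We have
\begin{align}
\nabla_{\bar l}f_{ik}&=-\beta_{k\bar l}f_i-\beta_{i\bar l}f_k,\label{d2}\\
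\nabla_{\bar l}f_{ijk}&=-\delta_{il}f_{jk}-\delta_{jl}f_{ik}-\delta_{kl}f_{ij}+O(t).\label{d3}
\end{align}
\end{prop}

\begin{proof}
We may work at the origin and assume $f(0)=0$. The Christoffel symbols of the
ball are $(\bar z_k\delta_{ip}+\bar z_i\delta_{kp})/(1-|z|^2)$, so at the origin
$f_{ij}$ and $f_{ijk}$ are ordinary partial derivatives. In particular they are
symmetric.

(a) For a unit vector $v$ write $f(xv)=\sum_{k\ge1}a_kx^k$. Then $\sum|a_k|^2\le1$
and $|a_1|^2=1-\beta(v)$, so $|a_2|^2+|a_3|^2\le\beta(v)\le t$. Now polarize.

(b) The function $\la f(xv)/x,a_1\ra$ is bounded by $1$ on the unit disc. The
Schwarz--Pick lemma gives $|\la a_2,a_1\ra|\le1-|a_1|^4\le2\beta(v)$. So
$|\theta(v,v,v)|\le4\beta(v)|v|$ for all $v$. Take $v=\xi_1v_1+\xi_2v_2+\xi_3v_3$ and
average over $|\xi_1|=|\xi_2|=|\xi_3|=1$. The mean of
$\bar\xi_1\bar\xi_2\xi_3\,\theta(v,v,v)$ is $2\theta(v_1,v_2,v_3)$, the mean of
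$\beta(v)$ is $\sum\beta(v_i)$, and $|v|\le3$.

(c) The curvature $[\nabla_{\bar l},\nabla_k]$ sends a $(1,0)$-form $\eta_i$ to
$-\delta_{kl}\eta_i-\delta_{il}\eta_k$, and a section $\sigma$ of $f^*T\B^m$ to
$\alpha_{k\bar l}\sigma+\la\sigma,f_l\ra f_k$. Applied to $f_i$, which is holomorphic,
this gives \eqref{d2}. Applied to $f_{ij}$ it gives \eqref{d3} with the remainder
$$-\nabla_k(\beta_{j\bar l}f_i+\beta_{i\bar l}f_j)-\beta_{k\bar l}f_{ij}+\theta_{ij\bar l}f_k .$$
This is $O(t)$ by (a), (b) and $t\le n$.
\end{proof}

\subsection{}
The remaining facts concern {\it compact quotients}. Let $e_k$ be the $k$-th
elementary symmetric function of the eigenvalues of a closed semipositive
$(1,1)$-form on $\Gamma\backslash\B^n$. The Khovanskii--Teissier inequalities (cf.
\cite[\S5]{Dm}) give
\begin{equation}\label{KT}
\E e_k\le\binom nk\Big(\frac{\E e_1}n\Big)^k .
\end{equation}

\begin{theorem}\label{known}
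(a) {\rm (\cite{BC1}, \cite[Th\'eor\`eme~3]{BC2})} Let $\Gamma_0$ be a cocompact
congruence lattice in $\PU(n,1)$, $n\ge2$. If it is of the simplest type, then
$4\lambda_1(\Gamma_0)\ge(10n-11)/25$. If $n+1$ is not a power of $2$, then
$4\lambda_1(\Gamma_0)\ge2n-1$.

\noindent
(b) {\rm \cite{AS}} If $\cL$ is an ample line bundle on a projective $m$-manifold
$N$ and $j\ge(m+1)(m+2)/2$, then the sections of $K_N\otimes\cL^j$ separate any two
distinct points.

\noindent
(c) {\rm \cite[\S7]{CT}} A non-constant harmonic map from a compact K\"ahler
manifold to a compact complex hyperbolic manifold is holomorphic or
antiholomorphic, or has a closed geodesic as its image, or factors through a
holomorphic map to a compact Riemann surface.
\end{theorem}

The next estimate is a version of the inequalities of Yang--Yau~\cite{YY} and
Bourguignon--Li--Yau~\cite{BLY}.

\begin{prop}\label{pencil}
Let $\Gamma\le\Gamma_0$ be cocompact lattices in $H$. Let $\cL$ be a
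$\Gamma$-equivariant Hermitian holomorphic line bundle on $\B^n$, with curvature
$\kappa=-i\partial\bar\partial\log\|\sigma\|^2$ for a local frame $\sigma$. If $\cL$ has
two linearly independent invariant holomorphic sections $\sigma_1,\sigma_2$, then
$\lambda_1(\Gamma_0)\le2\,[\Gamma_0:\Gamma]\,\E\tr\kappa$.
\end{prop}

\begin{proof}
Suppose first that $\Gamma=\Gamma_0$. Let $h=\sigma_1/\sigma_2$ and
$\eta=i\partial\bar\partial\log(1+|h|^2)$. Almost everywhere $\eta$ agrees with the
positive current $\kappa+i\partial\bar\partial\log(\|\sigma_1\|^2+\|\sigma_2\|^2)$, so
$\E\tr\eta\le\E\tr\kappa$. View $h$ as a map $(x_1,x_2,x_3)$ to the unit sphere in
$\R^3$. The image of the volume has no atoms, so by Hersch's lemma we can change
the basis $\sigma_1,\sigma_2$ to make $\E x_j=0$ for all $j$. The $x_j$ are bounded
and smooth outside an analytic set of codimension at least two. They satisfy
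$\sum x_j^2=1$ and $\sum|\partial x_j|^2=2\tr\eta$. Using them as test functions
gives the claim.

In general let $\gamma$ run over representatives of $\Gamma\backslash\Gamma_0$. The
bundle $\bigotimes\gamma^*\cL$ is $\Gamma_0$-equivariant, and the coefficients of the
polynomial $\prod\gamma^*(X\sigma_2-\sigma_1)$ are invariant sections of it. They are
not all proportional, because the root $X=h$ is not constant. So the first case
applies to this bundle.
\end{proof}

\section{The main analytic result}

By \eqref{zeta}, every average of the functions $\psi_\lambda$ begins with the term
$y^2/(2n(n+1))$. We show here that if the average is even, then this first term
governs it far away from the origin.

\begin{theorem}\label{even}
Let $\nu$ be a probability measure on $[0,\infty)$ with finite moments. Suppose that
$\Psi(y)=\int\psi_\lambda(y)\,d\nu(\lambda)$, $y\ge0$, extends to an even real analytic
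function on $\R$. Then

\noindent
(a) $\displaystyle\Psi(y)\approx\frac{y^2}{2n(n+1)}$ for $0\le y\le2$;

\noindent
(b) $\displaystyle\frac{\Psi(Y)}{Y^2}\ge\frac1{2n(n+1)}-Ce^{-cn}$ at $Y=e^{c_1n}$, for an
absolute constant $c_1>0$.
\end{theorem}

\begin{proof}
Fix $\ve=e^{-200}$ and let $I=[0,\ve(1-\ve)n^2]$. For $\lambda\in I$ we write
$\lambda=s(n-s)$ with $0\le s\le\ve n$, and denote by $[s]$ the integer nearest to $s$.
\medskip

{\noindent\bf Step 1:} {\it $\nu$ decays rapidly.}
Iterating $\varphi_\lambda=1-\lambda J\varphi_\lambda$ shows that $\psi_\lambda$ differs from
$\sum_{j<k}(-\lambda)^jJ^{j+2}1$ by at most $\lambda^ky^{k+2}$. As $\nu$ has finite
moments, the Taylor series of $\Psi$ in $\zeta=1-e^y$ is obtained by integrating
\eqref{zeta} term by term. Its coefficients are non-negative, and $\Psi$ is real
analytic for all $\zeta<1$. By Pringsheim's theorem the series converges for
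$|\zeta|<1$, and it represents $\Psi$ there.

Evaluate it at $\zeta=1-1/n$, where $\zeta^n\ge1/4$. By evenness and \eqref{psi} its
sum is $\Psi(-\log n)=\Psi(\log n)\le(\log n)^2/2n^2$. The term with $k=n$ therefore
gives
$$\int\frac{P_n(\lambda)-1}\lambda\,d\nu\le2(\log n)^2 .$$
The integrand is at least $\Pi(\lambda)/(n+1)$, where
$\Pi(\lambda)=\prod_{j=2}^{n-1}\big(1+\frac\lambda{j(n+j)}\big)$. So $\int\Pi\,d\nu\le n^2$.
For $\lambda\in I$ and $\ve n\le j<n$, the $j$-th factor of $\Pi$ is at least
$1+s/4j\ge e^{s/8j}$. The sum of $1/j$ over this range is at least $199$, so
$\Pi(\lambda)\ge e^{24s}$. Since $\Pi$ is increasing,
\begin{equation}\label{tail}
\int_Ie^{24s}\,d\nu\le n^2,\qquad 1-\nu(I)\le n^2e^{-24\ve n}.
\end{equation}
We also see that $\Psi$ is holomorphic for complex $|y|\le1/3$. There
$|\zeta|\le1/2$, so $|\Psi(y)|\le\Psi(-\log2)=\Psi(\log2)\le1$.
\medskip

{\noindent\bf Step 2:} {\it an entire approximation.}
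Let $k_0=\lfloor\ve n\rfloor$. Truncating \eqref{pfaff}, define for $\lambda\in I$
$$p_s(y)=\sum_{k=0}^{k_0}\frac{(s)_k^2}{(n)_k\,k!}(1-e^{-y})^k,\qquad
\tilde\psi_\lambda(y)=\frac{e^{-sy}p_s(y)-1+\lambda y/n}{\lambda^2},$$
and let $\tilde\Psi=\int_I\tilde\psi_\lambda\,d\nu$. For $k\ge1$ we have
$$\frac{(s)_k}{(n)_k}\le\frac sn(2\ve)^{\min(k-1,k_0)}.$$
We use this twice, together with $\sum_{k\ge1}(s)_kx^k/k!=(1-x)^{-s}-1$. First,
whenever $2\ve|1-e^{-y}|\le1/2$,
\begin{equation}\label{ps}
|p_s(y)-1|\le\frac s{2\ve n}(2^s-1)\le s^2e^s .
\end{equation}
This applies for complex $|y|\le10$. On that disc we also have
$|e^{-sy}-1+\lambda y/n|\le Cs^2e^{10s}$. As $\lambda\ge s$, we get from \eqref{tail}
\begin{equation}\label{disc}
|\tilde\psi_\lambda(y)|\le Ce^{11s},\qquad|\tilde\Psi(y)|\le Cn^2\qquad(|y|\le10).
\end{equation}
Second, for real $y\ge0$,
$$0\le\psi_\lambda(y)-\tilde\psi_\lambda(y)\le
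\frac s{n\lambda^2}(2\ve)^{k_0}(1-e^{-sy})\le y(2\ve)^{k_0}.$$
With \eqref{psi} and \eqref{tail} this shows that $\tilde\Psi\approx\Psi$ on $[0,2]$.

The function $\tilde\Psi-\Psi$ is bounded by $Cn^2$ on the disc $|y|\le1/3$ and is
exponentially small on one of its radii. By the two constants theorem it is
exponentially small for $|y|\le1/4$. So the same is true of
$\tilde\Psi(y)-\tilde\Psi(-y)$. By \eqref{disc} and the three circles theorem, this last
function is exponentially small for $|y|\le9$. Cauchy's estimate now gives
\begin{equation}\label{sym}
\tilde\Psi'(y)+\tilde\Psi'(-y)\approx0,\qquad
\tilde\Psi''(y)\approx\tilde\Psi''(-y)\qquad(|y|\le8).
\end{equation}

{\noindent\bf Step 3:} {\it $s$ is almost an integer.}
The function $p_s$ has period $2\pi i$, and the derivative of $e^{-sy}p_s(y)$ at $0$ is
$-\lambda/n$. Hence $\tilde\psi_\lambda'(\pm2\pi i)=(1-e^{\mp2\pi is})/n\lambda$. The first
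relation in \eqref{sym}, at $y=2\pi i$, becomes
$$\int_I\frac{4\sin^2\pi s}{n\lambda}\,d\nu\approx0 .$$
The integrand is non-negative and $\lambda\le n^2$, so
\begin{equation}\label{int}
\int_I|s-[s]|^2\,d\nu\approx0 .
\end{equation}

{\noindent\bf Step 4:} {\it conclusion.}
The function $e^{sy}\tilde\psi_\lambda''(y)$ is a polynomial in $e^{-y}$ of degree at most
$k_0$, with constant term $p_s(+\infty)/(n-s)^2$. Therefore
$$Q(y)=\int_Ie^{(s-[s])y}\,\tilde\psi_\lambda''(y)\,d\nu$$
has the form $\sum_{j=0}^nq_je^{-jy}$. For $|y|\le8$, \eqref{disc} gives
$$|Q(y)-\tilde\Psi''(y)|\le C\int_I|s-[s]|\,e^{11s}\,d\nu\approx0,$$
where we used the Cauchy--Schwarz inequality, \eqref{tail} and \eqref{int}. By
\eqref{sym}, $Q(y)\approx Q(-y)$ on the segment from $-\pi i$ to $\pi i$. Taking Fourier
coefficients we find $q_j\approx0$ for all $j\ge1$. Thus $\tilde\Psi''\approx q_0$ on
$[0,2]$. Now $\tilde\Psi(0)=\tilde\Psi'(0)=0$ and $\tilde\Psi''(0)=\nu(I)/(n(n+1))$. So
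$q_0\approx1/(n(n+1))$, and (a) follows by integration.

On the other hand,
$$q_0=\int_{[s]=0}\frac{p_s(+\infty)}{(n-s)^2}\,d\nu .$$
By \eqref{ps} the integrand differs from $n^{-2}$ by at most $Cs$. So \eqref{int} gives
$\nu\{[s]=0\}\approx n^2q_0\approx n/(n+1)$. By \eqref{int} and Chebyshev's inequality,
if $c_1>0$ is small enough, then all but an exponentially small part of this mass
lies in $\lambda\le e^{-2c_1n}$. For such $\lambda$, \eqref{psi} gives
$\psi_\lambda(Y)/Y^2\approx1/2n^2$. For all other $\lambda$ we have $\psi_\lambda(Y)\ge0$.
This proves (b).
\end{proof}

\section{Geometric application}

In this section $\Gamma$ is a cocompact lattice in $H$ and $f:\B^n\to\B^m$ is a
non-constant equivariant holomorphic map. Passing to a subgroup of finite index
does not change $\tau$, so we assume that $\Gamma$ is torsion-free. The tensors
$\alpha$, $\beta$, $\theta$ of \S2.2 are $\Gamma$-invariant, and
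$$\E u=n\tau,\qquad\E t=n(1-\tau).$$

\subsection{}
We first show that $\tau$ lies near one of the ends of its interval.

\begin{prop}\label{ends}
For every $m$ we have $\tau(1-\tau)\le Cm^{10}e^{-cn}$.
\end{prop}

\begin{proof}
For a smooth $\Gamma$-invariant function $h(z,w)$, let $\Av h$ be the mean of
$h(gz,gw)$ over $g\in\Gamma\backslash H$. It is a function of $y=\ell(z,w)$, and
$\Av\Delta_z=\Av\Delta_w=D\Av$. So if $h$ vanishes on the diagonal, then
$\Av h=J\Av\Delta_zh=J\Av\Delta_wh$. Put
$$L(z,w)=\ell(f(z),f(w)),\qquad\Psi=\Av(L^2).$$
We have $\Delta_wL=u(w)$, and by the Schwarz lemma $0\le L\le\ell$ and
$|\partial_wL|\le1$. Hence $\Av L=\tau y$ and
$$\Av\big(L\,u(w)\big)=J\Av\big(u(z)u(w)\big)\le\E(u^2)\,y/n .$$
Since $\Delta_w(L^2)=2L\,u(w)+2|\partial_wL|^2$, we obtain from \eqref{J}
\begin{equation}\label{upper}
\Psi(y)\le\frac{\E(u^2)}{n^2}\,y^2+\frac{2y}n .
\end{equation}

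We now check the hypotheses of Theorem~\ref{even}. Following~\cite{FH}, consider the
holomorphic map $F=\bigoplus_{k\ge1}f^{\otimes k}/\sqrt k$ into a Hilbert space. It
satisfies $\la F(z),F(w)\ra=-\log(1-\la f(z),f(w)\ra)$, so
$L(z,w)=|F(z)-F(w)|^2$. When $L^2$ is expanded, all the terms except
$2|F(z)|^2|F(w)|^2$ and $2|\la F(z),F(w)\ra|^2$ are harmonic in $z$ or in $w$. Therefore
$$\Delta_z\Delta_w(L^2)=2u(z)u(w)+2\sum_{i,j}|\la F_i(z),F_j(w)\ra|^2 .$$
This kernel is positive definite, and so is its average. Both $L^2$ and
$\Delta_w(L^2)$ vanish on the diagonal. Theorem~\ref{bochner} thus gives
$$\Psi=\mu\int\psi_\lambda\,d\nu,\qquad\mu=2\E(u^2+|\alpha|^2)\le4n^2,$$
for a probability measure $\nu$ with finite moments.

Next, the function $\la F(z_1)-F(z_2),F(w_1)-F(w_2)\ra$ is holomorphic in $z_1,z_2$ and
antiholomorphic in $w_1,w_2$. Such a function is determined by its restriction to
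$w_1=z_1$, $w_2=z_2$. Here the restriction is $L(z_1,z_2)$, so the function is
$\Gamma$-invariant. Let $\Xi(z_1,z_2,w_1,w_2)$ be the mean of its square over
$\Gamma\backslash H$. Then $\Psi(\ell(0,z))=\Xi(0,z,0,z)$ is real analytic and radial,
so $\Psi$ is real analytic on $[0,\infty)$, the point $0$ included. Near the origin
$$\Xi(z_1,z_2,w_1,w_2)=\Psi\Big(\log
\frac{(1-\la z_1,w_2\ra)(1-\la z_2,w_1\ra)}{(1-\la z_1,w_1\ra)(1-\la z_2,w_2\ra)}\Big),$$
because the two sides have the same restriction. Exchanging $z_1$ and $z_2$ preserves
the left side and changes the sign of the logarithm. So $\Psi$ is even near $0$, and
extends to an even real analytic function on $\R$.
\medskip

Comparing Theorem~\ref{even}(b) with \eqref{upper}, we get
$$\frac{\E(|\alpha|^2-u^2/n)}{n(n+1)}=\frac\mu{2n(n+1)}-\frac{\E(u^2)}{n^2}\le Ce^{-cn}.$$
As $|\alpha|^2\ge u^2/n$, this says $\E|\alpha|^2\approx\E(u^2)/n$. By \eqref{KT} with
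$k=2$ we have $\E(u^2-|\alpha|^2)\le\frac{n-1}n(\E u)^2$. Hence
$\E(u^2)\approx(\E u)^2=n^2\tau^2$ and $\mu\approx2n(n+1)\tau^2$. Now
Theorem~\ref{even}(a) yields
\begin{equation}\label{var}
\Av\big((L-\tau\ell)^2\big)=\Psi(y)-\tau^2y^2\approx0\qquad(0\le y\le2).
\end{equation}

It remains to use the dimension of the target. On the sphere $|z|=|w|=1/2$ we have
$\ell\le2$. By \eqref{var} there is $g\in H$ such that the kernels $e^{L(gz,gw)}$ and
$e^{\tau\ell(z,w)}$ define exponentially close operators on $L^2$ of this sphere,
taken with its probability measure. The formula for $\ell$ shows that the first
operator has rank at most $(m+1)^2$.

The second operator acts by a scalar on the holomorphic homogeneous polynomials of
degree $k\ge2$, which form a space of dimension $d_k=\binom{n+k-1}k$. Write
$(1-x)^\tau=1-\sum_{j\ge1}\gamma_jx^j$. Then $1\ge\gamma_1\ge\gamma_2\ge\dots\ge0$ and
$\gamma_k\ge\tau(1-\tau)/k^2$. The mean of $|v_1|^{2k}$ over the unit sphere is $1/d_k$.
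Applying the operator to $z_1^k$, we find that the scalar is
$$\Big(\frac43\Big)^{2\tau}\Big(-\frac{\gamma_k}{4^kd_k}+
\sum_{j\ge1}\frac{\gamma_j\gamma_{k+j}}{4^{k+2j}d_{k+j}}\Big).$$
Its modulus is at least $\gamma_k/(2\cdot4^kd_k)$. If $d_k>(m+1)^2$, then the first
operator kills a non-zero polynomial of degree $k$, and so
$$\tau(1-\tau)\le Ck^24^kd_k\,e^{-cn}.$$
Take the least $k\ge2$ with $d_k>(m+1)^2$. We may assume $(m+1)^2<2^{n-1}$, since
otherwise the proposition is trivial. Then $k<n$ and $2^k\le d_k\le n^2(m+1)^2$. So
$k^24^kd_k\le d_k^5\le n^{10}(m+1)^{10}$, which finishes the proof.
\end{proof}

\subsection{}
We now consider values of $\tau$ close to $1$. A priori $f$ could be far from an
isometry on a small part of the manifold, for example near a branch locus. The
following reverse H\"older inequality controls this.

\begin{prop}\label{holder}
$\E(t^3)\le n^C(\E t)^3$.
\end{prop}

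\begin{proof}
Put $R_{i\bar jk\bar l}=\la f_{ik},f_{jl}\ra$. From \eqref{d2} we get the Gauss equation
\begin{equation}\label{gauss}
\nabla_{\bar l}\theta_{ik\bar j}=R_{i\bar jk\bar l}-\beta_{k\bar l}\alpha_{i\bar j}
-\beta_{i\bar l}\alpha_{k\bar j}.
\end{equation}
Contract it over $k=l$ and over $i=j$, and subtract. Since $\alpha$ and $\beta$
commute, the result is
$$\sum_k\nabla_{\bar k}\theta_{ik\bar j}-\nabla_{\bar j}\theta'_i
=u\beta_{i\bar j}-t\alpha_{i\bar j}=n\beta_{i\bar j}-t\delta_{ij}.$$
Pair this with $t\beta$ and integrate by parts. As $|\beta|\le t$, we obtain
\begin{equation}\label{weight}
\E\big(t(n|\beta|^2-t^2)\big)\le3\E\big(t(|\theta|^2+|\theta'|^2)\big).
\end{equation}

Let $b_1\ge b_2\ge\dots\ge0$ be the eigenvalues of $\beta$ at a point, and let $U$ be
spanned by the first two vectors of a unitary eigenbasis. By
Proposition~\ref{point}(b), the value of $\theta$ on three unit vectors has modulus at
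most $18b_1$. If two of them lie in $U^\perp$, we can multiply the third by
$x\in(0,1]$ and get the bound $6(x^2b_1+2b_3)/x$. A suitable choice of $x$, or a
limit if $b_3=0$, gives $18\sqrt{b_1b_3}$.

In the eigenbasis, the components of $\theta$ with at least two indices in $\{1,2\}$
are coefficients of twelve linear or antilinear forms of norm at most $18b_1$. The
remaining components are at most $18\sqrt{b_1b_3}$. In the same way
$|\theta'|\le36b_1+18n\sqrt{b_1b_3}$, and clearly $t\le2b_1+nb_3$. Thus
$$|\theta|^2+|\theta'|^2+t^2\le C(b_1^2+n^3b_1b_3).$$
The point is that the coefficient of $b_1^2$ does not depend on $n$. Since
$|\beta|^2\ge b_1^2$, for large $n$ we deduce from \eqref{weight} that
$\E(tb_1^2)\le Cn^2\E(tb_1b_3)$. By the Cauchy--Schwarz inequality,
$$\E(tb_1^2)\le Cn^4\E(tb_3^2)\le Cn^5\E(b_1b_2b_3).$$
Finally $t^3\le n^2tb_1^2$, and $\E(b_1b_2b_3)\le(\E t)^3$ by \eqref{KT}.
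\end{proof}

\begin{prop}\label{top}
If $m\le n^2/5$, then either $f$ is a totally geodesic isometric embedding or
$1-\tau\ge n^{-C}$.
\end{prop}

\begin{proof}
Besides $R$ we use the tensors
$$r_{i\bar j}=\sum_kR_{i\bar jk\bar k},\qquad
B_{ik\bar j}=\sum_p\la f_{ikp},f_{jp}\ra,\qquad
T_{i\bar jk\bar l}=\sum_p\la f_{ikp},f_{jlp}\ra$$
and their traces $S=\sum_ir_{i\bar i}$, $B'_k=\sum_iB_{ik\bar i}$ and
$T'_{i\bar j}=\sum_kT_{i\bar jk\bar k}$. All of them are $O(t)$ by
Proposition~\ref{point}(a). A dot denotes the Hermitian product of tensors, and
$\equiv$ denotes equality up to $O(\E(t^{5/2}))$.

For an invariant tensor $X_{ik\bar j}=O(t)$ put, summing over all indices,
\begin{align*}
\cI_1&=\E\sum\nabla_{\bar l}X_{ik\bar j}\,\overline{R_{i\bar jk\bar l}},&
\cI_2&=\E\sum\nabla_{\bar k}X_{ik\bar j}\,\overline{r_{i\bar j}},\\
\cI_3&=\E\sum\nabla_{\bar l}X_{ik\bar i}\,\overline{r_{k\bar l}},&
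\cI_4&=\E\sum\nabla_{\bar k}X_{ik\bar i}\,S .
\end{align*}
By \eqref{d2}, both $\sum_l\nabla_lR_{i\bar jk\bar l}$ and $\nabla_kr_{i\bar j}$ equal
$B_{ik\bar j}+O(t^{3/2})$. Taking traces, both $\sum_l\nabla_lr_{k\bar l}$ and
$\nabla_kS$ equal $B'_k+O(t^{3/2})$. So integration by parts gives
\begin{equation}\label{parts}
\cI_1\equiv\cI_2,\qquad\cI_3\equiv\cI_4\equiv-\E\sum X_{ik\bar i}\,\overline{B'_k}.
\end{equation}

First take $X=\theta$. In \eqref{gauss} we may replace $\alpha$ by the identity
matrix at the cost of $O(t^2)$. We find
\begin{align*}
\cI_1&\equiv\E(|R|^2-2\beta\cdot r),&
\cI_2&\equiv\E(|r|^2-\beta\cdot r-tS),\\
\cI_3&\equiv\E(|r|^2-(n+1)\beta\cdot r),&
\cI_4&\equiv\E(S^2-(n+1)tS).
\end{align*}
In $(n+1)(\cI_1-\cI_2)-(\cI_3-\cI_4)$ the terms containing $\beta$ and $t$ cancel, and
we are left with
\begin{equation}\label{first}
(n+2)\E|r|^2\equiv\E\big((n+1)|R|^2+S^2\big).
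\end{equation}

Now take $X=B$. By \eqref{d3},
$$\nabla_{\bar l}B_{ik\bar j}=T_{i\bar jk\bar l}-\delta_{il}r_{k\bar j}
-\delta_{kl}r_{i\bar j}-R_{i\bar jk\bar l}+O(t^{3/2}).$$
From this and \eqref{parts},
\begin{align*}
\cI_1&\equiv\E(T\cdot R-2|r|^2-|R|^2),&
\cI_2&\equiv\E(T'\cdot r-(n+2)|r|^2),\\
\cI_3&\equiv\E(T'\cdot r-2|r|^2-S^2),&
\cI_4&\equiv-\E|B'|^2 .
\end{align*}
The relation $\cI_1-\cI_2+\cI_3-\cI_4\equiv0$ reads
\begin{equation}\label{second}
\E\big(|R|^2+S^2-(n-2)|r|^2\big)\equiv\E\big(T\cdot R+|B'|^2\big).
\end{equation}
Regard $T$ and $R$ as matrices with rows $(i,k)$ and columns $(j,l)$. They are Gram
matrices, so $T\cdot R\ge0$. Eliminating $|r|^2$ between \eqref{first} and
\eqref{second} gives
$$(n^2-2n-4)\E|R|^2\le4\E(S^2)+O(\E(t^{5/2})).$$
The matrix $R$ has trace $S$ and rank at most $m$, so $|R|^2\ge S^2/m\ge5S^2/n^2$. It
follows that $\E(S^2)=O(\E(t^{5/2}))$. By Proposition~\ref{holder},
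$\E S=O((\E t)^{5/4})$.

Finally, integrating the full trace of \eqref{gauss} gives
$$(n+1)\E t=\E(S+t^2+|\beta|^2).$$
Using Proposition~\ref{holder} once more, we get $\E t=O((\E t)^{5/4})$. So either
$\E t\ge n^{-C}$, or $t$ vanishes identically. In the latter case $f$ is isometric,
and it is totally geodesic by Proposition~\ref{point}(a).
\end{proof}

\subsection{}
The results stated in \S1 now follow quickly.

\begin{proof}[Proof of Theorem~\ref{gap}]
If $f$ is not a totally geodesic isometric embedding, then Propositions~\ref{ends}
and~\ref{top} give $\tau\le n^Ce^{-cn}$. This is at most $e^{-2c_0n}$ for a suitable
$c_0>0$ and all large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(a) Lift the map to an equivariant map $f:\B^n\to\B^m$. Let $k=(m+2)^2$. By
Theorem~\ref{known}(b), the sections of $K_N^k$ separate two points of the image
of $M$. So the pullback of $K_N^k$ to $M$ has two linearly independent sections. Its
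curvature is $k(m+1)f^*\omega$. By Theorem~\ref{known}(a) and
Proposition~\ref{pencil},
$$1\le\lambda_1(\Gamma_0)\le2e^{c_0n}(m+2)^3\,n\tau .$$
For large $n$ this forces $\tau>e^{-2c_0n}$, and Theorem~\ref{gap} applies.

(b) By the Eells--Sampson theorem the homomorphism is induced by a harmonic map
$M\to N$. The abelian subgroups of $\pi_1(N)$ are cyclic, so this map does not factor
through a point, a circle, or a surface of genus at most one. By (a) with $m=1$,
there is no non-constant holomorphic map from $M$ to a curve of higher genus. So by
Theorem~\ref{known}(c) the map is holomorphic or antiholomorphic. Apply (a) to $N$
or to its complex conjugate.

(c) A non-abelian free group of finite rank embeds in the fundamental group of a
curve of genus two. So (c) follows from (b) with $m=1$.
\end{proof}

\section{Remarks}

\subsection{}
The constants $n_0$ and $c_0$ are effective, but we made no attempt to optimize
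them, and the $n_0$ given by the proof is enormous. When $N$ is a curve and
$\Gamma=\Gamma_0$, one can do without Theorem~\ref{gap}. In this case $u\le1$, and
Proposition~\ref{pencil} applied to the pullback of $K_N$ gives
$\lambda_1(\Gamma)\le4$. By Theorem~\ref{known}(a) and (c), a torsion-free cocompact
congruence lattice therefore has no non-abelian free quotient if $n\ge9$ and $n+1$
is not a power of $2$.

\subsection{}
The manifolds $M$ of Theorem~\ref{main} do not fiber over hyperbolic orbifold curves
either. Such a curve, of genus $g$ and orbifold Euler characteristic $\chi$, carries a
line bundle of degree $g+1\le42|\chi|$ with two independent sections. This bundle has
a metric of curvature at most $84\,\omega$, and the proof of Theorem~\ref{main}(a)
goes through. By Delzant's description of the Bieri--Neumann--Strebel invariant of a
K\"ahler group~\cite{Dl}, it follows that the commutator subgroup of $\Gamma$ is
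finitely generated, however large the first Betti number of $M$ may be.

\subsection{}
Proposition~\ref{ends} is non-trivial for $m$ up to an exponential function of $n$.
The bound $m\le n^2/5$ is needed only in Proposition~\ref{top}, and it would be
interesting to know whether it can be made exponential too. The dimension of the
target has to enter somewhere: for every $\tau\in(0,1)$ there is an $H$-equivariant
holomorphic map from $\B^n$ to the infinite dimensional ball with
$f^*\omega=\tau\omega$ (see \cite{Ca}, \cite{Mn}).

\subsection{}
We do not know whether the second alternative of Theorem~\ref{gap} ever occurs for a
non-constant map when $n$ is large. If it does not, then Theorem~\ref{main} holds for
all torsion-free cocompact lattices. As it stands, our method says nothing about
free quotients of non-congruence subgroups of very large index. In particular, it
does not decide the question of~\cite{BL}, whether every finite group is the
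isometry group of a compact complex hyperbolic manifold of a fixed large dimension.

\end{document}
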